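\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\PPAD}{\textsf{PPAD}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\trans}{^{\intercal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cost}{\operatorname{Cost}}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\newcommand{\tS}{\tilde S}
\newcommand{\tT}{\tilde T}

\title{Smoothed Hardness of 2-player Nash Equilibria\\ at Every Constant Noise Magnitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
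\maketitle

\begin{abstract}
Take a worst-case $n\times n$ game with payoffs in $[-1,1]$ and add independent noise, uniform on $[-\sigma,\sigma]$, to every payoff. Boodaghians, Brakensiek, Hopkins, and Rubinstein [BBHR20] showed that finding a Nash equilibrium of the result is \PPAD-hard, under randomized reductions, when $\sigma$ is a sufficiently small constant. We show that this holds for \emph{every} constant $\sigma$, however large. The theorem extends to every bounded noise distribution that satisfies a doubling condition at the top of its support, including truncated Gaussians and all finitely supported distributions.

The earlier proof adds a random zero-sum game that overpowers the noise. In our setting the noise overpowers anything the reduction can add. We show, by counting equilibria one scale at a time, that a weak zero-sum game combined with two terms that reshape the tails of the payoffs still forces every equilibrium to have polynomially large support.
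\end{abstract}

\section{Introduction}

Two-player Nash equilibrium is \PPAD-complete in the worst case~\cite{DGP09,CDT09}. A game with i.i.d.\ uniform payoffs, on the other hand, has with high probability an equilibrium on at most two actions per player, which is easy to find~\cite{BVV07}. Smoothed analysis interpolates between these two situations. Hardness is known to survive a small constant amount of noise~\cite{BBHR20}, and one might expect tractability to set in once the noise is a hundred or a million times larger than the worst-case payoffs. In this paper we show that no constant ratio is enough.

\begin{definition}[\textbf{$X$-SMOOTHED-NASH}, \cite{BBHR20}]
Let $X$ be a distribution on $\R$. An adversary picks $W_A,W_B\in[-1,1]^{n\times n}$, after which an independent sample of $X$ is added to each entry of each matrix. The task is to output a Nash equilibrium of the resulting game with probability at least $1-1/n$.
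\end{definition}

\begin{definition}[Regular noise]
Let $X$ have bounded support with maximum $t^*$. We call $X$ \emph{regular} if there is a constant $C_X$ such that
$\Pr[X\ge t^*-2t]\le C_X\Pr[X\ge t^*-t]$ for all $t>0$.
\end{definition}

Regularity is invariant under scaling, so it says nothing about magnitude. Uniform, truncated Gaussian and Beta distributions are regular. So is every bounded distribution with an atom at $t^*$, and in particular every finitely supported one.

\begin{theorem}[Main Theorem]\label{thm:main}
For every regular distribution $X$, the problem $X$-SMOOTHED-NASH is \PPAD-hard under randomized polynomial-time reductions.\footnote{As in~\cite{BBHR20}, the reduction has to sample the noise. If $X$ cannot be sampled efficiently, it takes samples of $X$ as advice.} In particular this holds for uniform noise on $[-\sigma,\sigma]$, for every constant $\sigma>0$.

Hardness persists if the algorithm only has to find a $1/n$-well-supported equilibrium, and only with probability $n^{-a}$, where $a>0$ depends on $X$.
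\end{theorem}

After rescaling, the theorem says that an adversary who may shift the payoffs of a uniformly random game by an arbitrarily small constant, without seeing them, can make that game intractable.

\subsection{Historical context}

Spielman and Teng~\cite{ST06} conjectured that two-player Nash equilibrium has polynomial smoothed complexity. Chen, Deng, and Teng~\cite{CDT09} proved hardness for noise of magnitude $1/\mathrm{poly}(n)$, and conjectured that noise of constant magnitude makes the problem easy. Rubinstein's inapproximability theorem~\cite{Rub16} gives a quasi-polynomial lower bound for small constant noise, under the Exponential Time Hypothesis for \PPAD. Hardness of approximation can give no more than that~\cite{LMM03}, and it gives nothing when the noise exceeds the range of the payoffs.

The closest result to ours is the main theorem of Boodaghians, Brakensiek, Hopkins, and Rubinstein~\cite{BBHR20}: there is a small universal $\eps>0$ such that $X$-SMOOTHED-NASH is \PPAD-hard for all $X$ supported on $[-\eps,\eps]$. We keep two of their ideas. The hard game is blown up into blocks, so that noise averages out against well-spread strategies. A random zero-sum game is then added to exclude the other strategies. Their analysis compares the gain from deviating in the zero-sum game with the largest effect the noise can have, which is why $\eps$ must be small.

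\begin{remark*}[What remains open]
For small noise, \cite{BBHR20} needs no regularity. We do not know whether Theorem~\ref{thm:main} holds for irregular bounded noise of large magnitude, and we make no claim about unbounded noise. The exponent in the running time of our reduction depends on $X$.
\end{remark*}

\subsection{Intuition and roadmap}

A weak zero-sum term acts through selection. The rows in Alice's support were selected for being good for her, so they are slightly bad for Bob on exactly the columns that he plays. We weigh the improbability of overcoming this bias against the number of candidate equilibria.

To do so, we rescale each mixed strategy so that the number of actions with a given payoff against it decays at unit exponential rate near the top. Let $M_x$ and $M_y$ be the total weights of the rescaled strategies, with each weight capped at~$1$. Let $k$ be the total size of the supports, and suppose $k$ is below a small power of $n$.

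\paragraph{We first count whole equilibria.}
Their expected number is roughly $(CM_xM_y/k)^{k/2}e^{-cM_xM_y}$, which forces $M_xM_y=\Theta(k)$. When the noise is large, $c$ is tiny and this number is exponentially large, so there is no contradiction yet.

\paragraph{We then count their heavy parts.}
Repeating the count for the actions above each weight threshold gives a recursion over scales. It leaves one possibility: one player puts almost all her weight on a bounded number of actions, and the other is much more spread out.

\paragraph{Finally we rule out this lopsided case.}
Here the bias against a column grows with that column's own weight. Since all columns in the support are tied, their weights are nearly determined by the heavy rows. The count drops from $e^{O(k)}$ to $e^{\eta k}$ with $\eta$ as small as we like. This is too few candidates to make the heaviest row a best response.

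\paragraph{Putting the construction together.}
The counts need the decay rate to be comparable across blocks, however the hard game favors one block over another. Uniform noise alone does not have this property. We obtain it by adding a term with a thin upper tail and a polynomially small Gaussian. Also, we do not show that equilibria have small $\ell_2$ norm, as~\cite{BBHR20} does. We encode the hard game so that very heavy actions carry almost no signal, and decode from the rest of each strategy.

Section~\ref{sec:reduction} gives the reduction. Section~\ref{sec:support} carries out the three counts. Section~\ref{sec:spread} turns large supports into the spreading property used in decoding.

\subsection{Additional related work}

First-moment counts of equilibria in i.i.d.\ games appear in~\cite{MB05,BVV07}, and our first count is a discretized relative of these. Berg~\cite{Ber00} used the replica method to study equilibria of games with correlated Gaussian payoffs. Random zero-sum games are studied in~\cite{Jon04,CM26}, and random win-lose games in~\cite{CLVZ25}. Our second count is a form of dyadic chaining. The effect of a column's weight on its own payoff, which drives the third, is analogous to the Onsager reaction term for spin glasses~\cite{TAP77}.

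\section{Preliminaries}

Alice picks a row and is paid according to $A$; Bob picks a column and is paid according to $B$. The letter $i$ always denotes a row and $j$ a column. Every statement about Alice has a counterpart for Bob, which we use freely. A pair of mixed strategies is an \emph{$\eps$-approximate} equilibrium if neither player can gain more than $\eps$ by deviating. It is \emph{$\eps$-well-supported} if every action in either support is within $\eps$ of a best response.

\begin{theorem}[\cite{CDT09}]\label{thm:cdt}
Finding a $1/b$-approximate equilibrium of a game $P,Q\in[0,1]^{b\times b}$ is \PPAD-complete.
\end{theorem}

\subsection{Conventions}

The letters $c,C$, and the $O(\cdot)$ notation, stand for positive constants that depend only on $X$ and may change from line to line. We use three further constants, chosen in this order: a small $\delta$, a large integer $D$, and a small $\gamma$ with $1/\gamma$ an integer. It is important that \emph{$c$ and $C$ do not depend on $\delta,D,\gamma$}. Finally $n$ is large in terms of all of these.

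We write $\bar t=\min(t,1)$, and apply this to vectors coordinatewise. Also $t^+=\max(t,0)$, $t^-=\max(-t,0)$ and $\log^+t=(\log t)^+$. A \emph{scale} is a power of two $s\le1$. The vector $y^s$ is $y$ rounded down to multiples of $s$.

\subsection{Concentration and tilting}

\begin{lemma}[\cite{BBHR20}, Lemma 3]\label{lem:bilinear}
Let $Y$ be an $n\times n$ matrix with independent centered subgaussian entries of variance proxy $O(1)$. With probability $1-O(1/n)$, all $x,y\in\R^n$ satisfy
$|x\trans Yy|\le C\sqrt{\log n}\,(\|x\|_1\|y\|_2+\|x\|_2\|y\|_1)$.
\end{lemma}

Let $\Lambda(t)=\log\E e^{t\xi}$. The \emph{tilt} of $\xi$ by $t$ has density $e^{t\xi-\Lambda(t)}$ with respect to the law of $\xi$. Its mean is $\Lambda'(t)$, its variance is $\Lambda''(t)$, and its relative entropy is $t\Lambda'(t)-\Lambda(t)=\int_0^t r\Lambda''(r)\,dr$. Tilting a sum of independent variables tilts each summand and keeps them independent. If $\xi$ lies in an interval of length one, a further tilt by $\tau$ changes its density, and hence its variance, by a factor of at most $e^{|\tau|}$.

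Log-concavity is preserved by tilts and by independent sums. A log-concave density on $\R$ with variance $V$ is at most $1/\sqrt V$ everywhere, and at least $c/\sqrt V$ within distance $c\sqrt V$ of its mean~\cite[Section 5]{LV07}.

\section{The Construction, and Proof of Theorem~\ref{thm:main}}\label{sec:reduction}

\subsection{The game}

Shifting and rescaling all payoffs, we replace $X$ by $4(X-t^*)$ and allow the adversary entries in $[-4,4]$. Thus the top of the support of $X$ is $0$. Given $P,Q\in[0,1]^{b\times b}$, set
\[
n=b^{1000/\gamma},\qquad \lambda=b^{-20},\qquad \kappa=n^{-\gamma},\qquad L=\frac{\log n}{D+1/2}.
\]
Split the rows, and the columns, into $b$ equal blocks, and let $[i]$ be the block of $i$. Define
\begin{align*}
A_{ij}&=N_{ij}-U_{ij}+\kappa G_{ij}+Z_{ij}-1,\\
B_{ij}&=N'_{ij}-U'_{ij}+\kappa G'_{ij}-Z_{ij}-1,
\end{align*}
where all variables are independent. The matrices $N,N'$ are the noise, with entries drawn from $X$. The reduction supplies the rest. The entries of $Z$ are uniform on $[-1,1]$, and those of $G,G'$ are standard Gaussians. The entry $U_{ij}$ has the log-concave density proportional to
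\[
\exp\Big(-\frac1{r+1/L}-\lambda P_{[i][j]}\,r\Big),\qquad r\in[0,1],
\]
and $U'_{ij}$ is defined in the same way from $Q$. Since the signal is a small tilt of $U_{ij}$,
\begin{equation}\label{eq:mean}
\E A_{ij}=a_0+a_1\lambda P_{[i][j]}+O(\lambda^2),\qquad a_1\ge c,
\end{equation}
where $a_0,a_1$ do not depend on $i,j$.

We assume throughout that all $|G_{ij}|,|G'_{ij}|\le\log n$, and that Lemma~\ref{lem:bilinear} holds for $A-\E A$ and $B-\E B$. This has probability $1-O(1/n)$. Then the adversary's entries lie in $[-4,4]$, all payoffs lie in $[-C,\kappa\log n]$, and $A_{ij}+B_{ij}\le-1$.

\subsection{Normalizing strategies}

Let $\Lambda_{ij}(t)=\log\E e^{tA_{ij}}$. Consider an entry whose signal $P_{[i][j]}$ is zero, tilted by $t$. Let $e(t)$ be its relative entropy, and let $v(t)$ be the variance of $t(-U_{ij}+\kappa G_{ij})$. Changing the signal changes $\Lambda_{ij}$ by at most $\lambda$, and changes these two quantities by a factor of at most $e^\lambda$. The following lemma is the only place where regularity is used. It is proved in Appendix~\ref{app:entry}.

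\begin{lemma}\label{lem:entry}
Let $0\le t\le\kappa^{-2}$, and let $\E_t$ denote expectation under the tilt of $A_{ij}$ by $t$.
\begin{enumerate}
\item[(a)] We have $c\bar t^{\,2}\le v(t)\le te'(t)\le Cv(t)$ and $v(t)\le C\bar t^{\,2}\log^2n+\kappa^2t^2$. Also $\E_t|t(N_{ij}+Z_{ij}-1)|^3\le C\bar t^{\,3}$.
\item[(b)] We have $e(t)=\kappa^2t^2/2+e_0(t)$, where $e_0$ is increasing and $c\log(1+t^2)\le e_0(t)\le C\min(t^2,\sqrt t)$. If $t\le L^2$ then $e_0(t)\le Cv(t)$. If $t\ge L^2$ then $|e_0(t)-L|\le C\gamma\log n$.
\item[(c)] We have $\E_t[\,U_{ij}+|N_{ij}|+|Z_{ij}-1|\,]\le C\min(1,\,t^{-1/2},\,t^{-1}\log n)$.
\end{enumerate}
\end{lemma}

For $y\ge0$ let $\cE(y)=\sum_je(y_j)$ and $\cV(y)=\sum_jv(y_j)$. The ratio $v(t)/t^2$ is bounded, and changes by a bounded factor when $t$ moves by $O(1)$. Treating the coordinates with $\ty_j\ge y_j/2$ and $\ty_j<y_j/2$ separately, we get
\begin{equation}\label{eq:stable}
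\cV(\theta y)\le C\,\cV(\theta\ty)+C\|y-\ty\|_2^2\qquad\text{if }\ty\ge0,\ \|y-\ty\|_\infty\le1,\ 0\le\theta\le2.
\end{equation}

Call $y$ \emph{normalized} if $\cE(y)=\log n$, and define its \emph{mass} to be $M_y=\|\bar y\|_1$. Every mixed strategy has a unique normalized multiple. By Lemma~\ref{lem:entry}(b), a normalized $y$ satisfies
\begin{equation}\label{eq:norm}
\|y\|_\infty\le\frac{\sqrt{2\log n}}\kappa,\qquad \|\bar y\|_2^2+\sum_j\log^+y_j\le C\log n,\qquad 1\le M_y\le\|y\|_1\le n^{0.6}.
\end{equation}
In these units the upper tail of a payoff decays at roughly unit rate, as we show in Appendix~\ref{app:tail}.

\begin{lemma}\label{lem:tail}
There is $\eps_0=c/D$ such that the following holds for every fixed normalized $y$. First, $\cE(y/2)\le(1-\eps_0)\log n$. Second, suppose $\Pr[(Ay)_i>u]\le n^{-1+\eps_0/2}$. Then there is a multiple $\theta\in[1/2,2]$ of $n^{-3\gamma}$ such that
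\[
J=\theta u-\sum_j\Lambda_{ij}(\theta y_j),\qquad V=\cV(\theta y),\qquad q=e^{-J}/\sqrt V
\]
satisfy $J\ge0$, $\ cL\le V\le C\log^3n$, $\ u\ge\sum_jy_j\Lambda_{ij}'(\theta y_j)$, and
\[
q\le C\Pr[\theta((Ay)_i-u)>3]+C/n,\qquad \Pr[\theta((Ay)_i-u)\ge-w]\le Ce^wq\quad(w\ge0).
\]
\end{lemma}

From now on, an \emph{equilibrium} $(x,y)$ is an $n^{-0.9}$-well-supported equilibrium of $(A,B)$ with both strategies normalized. Its supports are $S$ and $T$. We put $u=\max_i(Ay)_i$ and $u_B=\max_j(B\trans x)_j$. By~\eqref{eq:norm}, $(Ay)_i\ge u-n^{-0.3}$ for $i\in S$. When $y$ and $u$ come from an equilibrium, an expression such as $\Pr[(Ay)_i>u]$ refers to a fresh copy of the game, with $y$ and $u$ held fixed.

\subsection{Decoding}

The next lemma is proved in Sections~\ref{sec:support} and~\ref{sec:spread}.

\begin{lemma}\label{lem:spread}
With probability $1-O(n^{-\gamma})$, every equilibrium has $M_x,M_y\ge b^{50}$.
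\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(x,y)$ be an equilibrium. Write $y=y^\sharp+y^\flat$, where $y^\sharp$ holds the coordinates that are at least $1$, and split $x$ in the same way. By~\eqref{eq:norm} and Lemma~\ref{lem:spread}, $y^\sharp$ has at most $C\log n$ nonzero coordinates, $\|y^\flat\|_2\le C\sqrt{\log n}$, and $\|y^\flat\|_1\ge b^{50}/2$. Let $\hat x,\hat y$ be the distributions on blocks induced by $x^\flat/\|x^\flat\|_1$ and $y^\flat/\|y^\flat\|_1$. We show that they form a $1/b$-approximate equilibrium of $(P,Q)$.

Every row has $(Ay^\sharp)_i\le\kappa\log n\,\|y^\sharp\|_1\le\log^3n$. We claim that each block contains $b^{100}$ rows with $(Ay^\sharp)_i\ge-2\log^3n$. Fix one of the $n^{O(\log n)}$ possible values $\ty$ of $\lfloor y^\sharp\rfloor$, and tilt each $A_{ij}$ in row $i$ by $\ty_j/2$. By Lemma~\ref{lem:entry}, $(A\ty)_i$ then has mean at least $-C\log^2n$ and variance at most $C\log^3n$. So the event $(A\ty)_i\ge-\log^3n$ has tilted probability $p=1-o(1)$. The tilt has relative entropy $h\le(1-\eps_0)\log n+o(1)$, by Lemma~\ref{lem:tail}. By the data processing inequality, the true probability of the event is at least $e^{-(h+\log2)/p}\ge n^{-1+\eps_0/2}$. The expected number of such rows in a block is thus at least $2b^{100}$. A Chernoff bound and a union bound prove the claim for all $y$ at once, with probability $1-O(1/n)$.

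Let $\hat A$ be the $b\times b$ matrix of block means~\eqref{eq:mean}. Average $(Ay)_i\le u$ over these $b^{100}$ rows of a block $\alpha$, and average $(Ay)_i\ge u-1$ with weights $x^\flat$. Lemma~\ref{lem:bilinear} gives
\[
(\hat A\hat y)_\alpha-\frac{C\log^3n}{b^{50}}\ \le\ \frac u{\|y^\flat\|_1}\ \le\ \hat x\trans\hat A\hat y+\frac{C\log^3n}{b^{50}}.
\]
Hence $(P\hat y)_\alpha-\hat x\trans P\hat y\le C\lambda+Cb^{-30}\log^3n\le1/b$. The same holds for Bob.

The reduction samples the game and calls the algorithm. A $1/n$-well-supported equilibrium of the rescaled game is an equilibrium in our sense, even if payoffs are rounded to $O(\log n)$ bits. The reduction tries all $O(n^2)$ ways of deleting the heaviest actions of the two players, and checks each resulting pair $(\hat x,\hat y)$. If the algorithm succeeds with probability $n^{-\gamma/2}$, one round succeeds with probability $n^{-\gamma/2}-O(n^{-\gamma})$. Polynomially many rounds therefore solve the problem of Theorem~\ref{thm:cdt}.
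\end{proof}

\section{No Equilibrium Has Small Support}\label{sec:support}

Let $k=|S|+|T|$, and call an equilibrium \emph{small} if $k\le n^{\gamma/2}$. This section proves the following.

\begin{lemma}\label{lem:support}
With probability $1-O(n^{-\gamma})$, there is no small equilibrium.
\end{lemma}

We also assume the event of Lemma~\ref{lem:ties} below, whose proof is independent of this section. It guarantees that Lemma~\ref{lem:tail} applies to every row and column of a small equilibrium.

\subsection{Profiles and residuals}

Fix a small equilibrium. Lemma~\ref{lem:tail} gives each row a triple $(\theta_i,J_i,V_i)$, which depends only on its block. If $k<b^3$, we instead give all rows the triple of the first row. Round $J_i$ to a multiple of $n^{-3\gamma}$ and $V_i$ to a power of two. Columns get triples $(\phi_j,J_j,V_j)$ in the same way. We call this data the \emph{profile}. Since $J_i\le C\|y\|_1\le n^{3\gamma}$, and $b\log n\le\sqrt k$ when $k\ge b^3$, there are at most $\exp(C\gamma\log n+C\sqrt k)$ profiles for each $k$. Define
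\[
q_i=\frac{e^{-J_i}}{\sqrt{V_i}},\qquad K_A=1+\sum_iq_i,\qquad
\Delta_i(\ty)=\theta_i(A\ty)_i-\sum_j\Lambda_{ij}(\theta_i\ty_j)-J_i,
\]
and similarly $q_j$, $K_B$ and $\Delta_j(\tx)$. Then
\begin{gather}
\Delta_i(y)\le k^{-4}\text{ for all }i,\qquad |\Delta_i(y)|\le k^{-4}\text{ for }i\in S,\label{eq:P1}\\
q_i\le C\Pr[\Delta_i(y)>2]+C/n,\qquad 2\cV(\theta_iy)\ge V_i\ge cL,\label{eq:P2}\\
u\ge\sum_jy_j\Lambda'_{ij}(\theta_iy_j)-1\ge-C\sqrt{M_y\|y\|_1}.\label{eq:P3}
\end{gather}
When $k<b^3$ we used here that $\lambda k\le k^{-5}$ and $\lambda k\log n=o(1)$. Indeed, changing the block of a row changes the density of its entries on $T$ by a factor of at most $e^{\lambda k}$. It changes $\sum_j\Lambda_{ij}$ by at most $\lambda k$, and the sum in~\eqref{eq:P3} by $O(\lambda k\log n)$. The last step of~\eqref{eq:P3} is Lemma~\ref{lem:entry}(c) and Cauchy--Schwarz, as $\min(t,\sqrt t)=\sqrt{t\bar t}$.

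\begin{claim}\label{cl:oneside}
Either $c\log n\le\|y\|_1\le CM_y$, or the same holds for $x$. In particular $k\ge\max(M_x,M_y)\ge c\log n$.
\end{claim}
\begin{proof}
Since $A_{ij}+B_{ij}\le-1$, we have $u/\|y\|_1+u_B/\|x\|_1\le-1/2$. If $u\le-\|y\|_1/4$, then~\eqref{eq:P3} gives $\|y\|_1\le CM_y\le Ck$. Hence $\log n=\cE(y)\le C\|y\|_1$. The other case is symmetric.
\end{proof}

Let $z(t)=\log\E e^{tZ_{ij}}=\log(\sinh t/t)$, so that $|z'|\le1$ and $c(1+|t|)^{-2}\le z''(t)\le1$. The joint log-moment generating function of $(A_{ij},B_{ij})$ at $(a,a')$ is the sum of the two marginal ones, minus
\[
\Phi(a,a')=z(a)+z(a')-z(a-a')=\int_0^a\!\!\int_0^{a'}z''(r-r')\,dr'\,dr.
\]
This function measures the bias caused by the zero-sum game. It is symmetric, and for $a,a'\ge0$,
\begin{equation}\label{eq:Phi}
\Phi\ge c\,\bar a\,\bar a',\qquad 0\le\partial_1\Phi\le2\bar a',\qquad \partial_1\Phi\ge c\,\bar a'\text{ if }a\le2,\qquad |\partial_2\Phi-z'(a)|\le3\bar a'.
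\end{equation}

The \emph{residuals} $R^A_{ij},R^B_{ij}$ are $A_{ij},B_{ij}$ minus their means under the joint tilt by $(\theta_iy_j,\phi_jx_i)$. For instance, $R^A_{ij}=A_{ij}-\Lambda'_{ij}(\theta_iy_j)+\partial_1\Phi(\theta_iy_j,\phi_jx_i)$. They are $O(1)$. By Taylor's theorem,
\begin{equation}\label{eq:taylor}
\Delta_i(\ty)=\Delta_i(y)+\theta_i\sum_j(y_j-\ty_j)\big(\partial_1\Phi(\theta_iy_j,\phi_jx_i)-R^A_{ij}\big)+O(\|y-\ty\|_2^2).
\end{equation}
For a set of rows $\tS$ and a set of columns $\tT$, let $H(\tS,\tT)$ be the maximum of $(\sum_{I\times I'}R_{ij})^2/(|I||I'|)$ over nonempty $I\subseteq\tS$, $I'\subseteq\tT$ and $R\in\{R^A,R^B\}$. It is zero if either set is empty. Splitting $I$ by sign gives
\begin{equation}\label{eq:cut}
\sum_{i\in I}\Big|\sum_{j\in I'}R_{ij}\Big|\le2\sqrt{|I||I'|\,H(\tS,\tT)},
\end{equation}
and likewise with rows and columns exchanged.

For a scale $s$, let $S_s=\{i:x_i\ge s\}$ and $T_s=\{j:y_j\ge s\}$. Binary expansion gives
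\begin{equation}\label{eq:digits}
y-y^s=\sum_{s'<s}s'\,\one_{I'(s')}\qquad\text{for some sets }I'(s')\subseteq T_{s'}.
\end{equation}

\subsection{A counting inequality}

A \emph{rounding} of a small equilibrium consists of the following.
\begin{itemize}
\item Powers of two $g_x,h_x,w_A\in[k^{-4},2]$ with $g_x\le\min(1,h_x)$.
\item A set $\tS$ of at most $2k$ rows, and a width $w_i\in\{w_A,2\}$ for each $i\in\tS$.
\item A vector $\tx\ge0$ supported in $\tS\cap S$, whose entries are multiples of $g_x$, with $\|x-\tx\|_\infty\le g_x$.
\item The corresponding data $g_y,h_y,w_B,\tT,(w_j),\ty$ for columns.
\end{itemize}
The rounding is \emph{fine} if $g_x,g_y\le2k^{-2}$. If it is not fine, we require all widths to equal $2$. Let
\[
\Cost_A=|\tS|\log\frac{K_A}{|\tS|}+|\supp\tx|\log\frac{h_x}{g_x}+2\sum_{i\in\tS}\log\Big(1+\frac{\bar x_i}{h_x}\Big)+C|\tS|\big(1+\|y-\ty\|_2^2\big),
\]
and define $\Cost_B$ symmetrically. We write $M_{\tx}=\sum_i\min(\tx_i,1)$, and similarly $M_{\ty}$.

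\begin{lemma}\label{lem:count}
With probability $1-O(1/n)$, every rounding of every small equilibrium satisfies
\begin{multline*}
\sum_{i\in\tS}\Big(\Delta_i(\ty)-\frac{|\Delta_i(\ty)|}{w_i}-\log w_i\Big)+\sum_{j\in\tT}\Big(\Delta_j(\tx)-\frac{|\Delta_j(\tx)|}{w_j}-\log w_j\Big)\\
+cM_{\tx}M_{\ty}+cH(\tS,\tT)+c\,\one_{\rm fine}(K_A+K_B)\ \le\ \Cost_A+\Cost_B+C(\log n+\sqrt k).
\end{multline*}
\end{lemma}

\begin{proof}
A \emph{template} records $k$, a profile, the data of a rounding, and a test. A test is a choice of player, sets $I\subseteq\tS$ and $I'\subseteq\tT$, and a multiple $\tau\in[-1,1]$ of $1/n$. Give each template the weight
\[
\pi=e^{-C(\log n+\sqrt k+|\tS|+|\tT|)}\,\pi_A\pi_B,\qquad
\pi_A=|\tS|!\prod_{i\in\tS}\frac{q_i}{K_A}\prod_{i\in\supp\tx}\frac{g_x/h_x}{(1+\tx_i/h_x)^2},
\]
with $\pi_B$ defined symmetrically. The factor $|\tS|!\prod q_i/K_A$ sums to at most $1$ over sets of a given size. Each factor of the last product sums to at most $1$ over the values of $\tx_i$. So the total weight is at most $1$.

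For a template, tilt each pair $(A_{ij},B_{ij})$ in $\tS\times\tT$ by $(\theta_i\ty_j,\phi_j\tx_i)$, adding $\tau$ to the tested player's tilt on $I\times I'$. Let $\mathcal L$ be the density of this tilt, and put
\[
\Xi=\mathcal L\cdot\prod_{i\in\tS}\frac{e^{-|\Delta_i(\ty)|/w_i}}{w_i}\prod_{j\in\tT}\frac{e^{-|\Delta_j(\tx)|/w_j}}{w_j}.
\]
For a fine template, multiply $\Xi$ by the indicator that $\Delta_i(\ty)\le1$ for all $i\notin\tS$ and $\Delta_j(\tx)\le1$ for all $j\notin\tT$. By Markov's inequality, with probability $1-1/n$ every template has
\begin{equation}\label{eq:markov}
\Xi\le n\,\E\Xi/\pi.
\end{equation}
We estimate both sides for a template that arises from a small equilibrium.

\emph{The expectation.} Under the tilt, condition on $Z,N,N'$. The variables $\Delta_i(\ty)$, $i\in\tS$, and $\Delta_j(\tx)$, $j\in\tT$, are then independent and log-concave, and $\Delta_i(\ty)$ has variance at least $c\cV(\theta_i\ty)$. So row $i$ contributes a factor of at most
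\[
\min\Big(\frac1{w_i},\frac C{\sqrt{\cV(\theta_i\ty)}}\Big)\le\frac{C(1+\|y-\ty\|_2)}{\sqrt{V_i}}.
\]
To see this, note that by~\eqref{eq:stable} and~\eqref{eq:P2}, either $\cV(\theta_i\ty)\ge cV_i$ or $\|y-\ty\|_2^2\ge cV_i$. In the second case the rounding is not fine, so $w_i=2$.

The conditions in the indicator involve disjoint sets of entries outside $\tS\times\tT$. For a fine rounding, $|\Delta_i(\ty)-\Delta_i(y)|=O(1/k)$ whenever the Gaussians in row $i$ are at most $\log n$ in size. Thus~\eqref{eq:P2} gives $\Pr[\Delta_i(\ty)>1]\ge cq_i-C/n$. Since $q_i\le C$, the indicator has expectation at most $\exp(-c(K_A+K_B)+C(1+|\tS|+|\tT|))$.

\emph{The value.} The indicator equals one by~\eqref{eq:P1}. Let $\tilde R$ be the tested player's residual, computed at $(\tx,\ty)$. By Taylor's theorem,
\[
\log\mathcal L\ge\sum_{i\in\tS}(J_i+\Delta_i(\ty))+\sum_{j\in\tT}(J_j+\Delta_j(\tx))+\sum_{i,j}\Phi(\theta_i\ty_j,\phi_j\tx_i)+\tau\sum_{I\times I'}\tilde R_{ij}-C\tau^2|I||I'|.
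\]
The sum of $\Phi$ is at least $cM_{\tx}M_{\ty}$ by~\eqref{eq:Phi}. Take the player and sets that attain $H(\tS,\tT)$, and the best $\tau$. It lies in $[-1,1]$ if $C$ is large, and rounding it costs $O(1)$. We have $|\tilde R_{ij}-R_{ij}|\le C(|x_i-\tx_i|+|y_j-\ty_j|)$, so the last two terms total at least
\[
cH(\tS,\tT)-C|\tS|\,\|y-\ty\|_2^2-C|\tT|\,\|x-\tx\|_2^2-C.
\]
Now take logarithms in~\eqref{eq:markov}. The terms $J_i$ and $\frac12\log V_i$ cancel against $\log q_i$. Finally, $\log(1+\tx_i/h_x)\le\log2+\log(1+\bar x_i/h_x)+\log^+x_i$, and $\sum_i\log^+x_i\le C\log n$.
\end{proof}

We assume this event from now on.

\subsection{Counting whole equilibria}

\begin{lemma}\label{lem:whole}
Every small equilibrium has the following properties.
\begin{enumerate}
\item[(a)] $ck\le M_xM_y\le Ck$ and $K_A,K_B\le Ck$.
\item[(b)] If $T^+$ is a set of at most $k$ columns outside $T$, then $H(S,T\cup T^+)\le Ck+C\sum_{j\in T^+}|\Delta_j(x)|$.
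\item[(c)] If $|S_s|\le ck$, then $\sum_{i\notin S_s}x_i\ge cM_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_x$ be the least power of two such that $h_x\ge k^{-3}$ and $\sum_i\log(1+\bar x_i/h_x)\le k$. Then $h_x\le2M_x/k$. Let $g_x$ be $k^{-2}\sqrt{h_x}$ rounded down to a power of two, and define $h_y,g_y$ likewise. Take $\tS=S$ and $\tT=T\cup T^+$. Rows of $S$ get a width $w_A$ within a factor two of $\sqrt k\,g_y$. Columns of $T$ get a width $w_B$ within a factor two of $\sqrt k\,g_x$. Columns of $T^+$ get width $2$.

Round the coordinates of $y$ to adjacent multiples of $g_y$, independently and without bias. By~\eqref{eq:P1} and~\eqref{eq:taylor}, the expected value of $|\Delta_i(\ty)|$ is at most $Cw_A$ for $i\in S$. Fix an outcome with $\sum_{i\in S}|\Delta_i(\ty)|\le Ckw_A$, and choose $\tx$ in the same way.

This rounding is fine. Both $\log w_A+\log(h_x/g_x)$ and $\log w_B+\log(h_y/g_y)$ equal $\frac12\log(kh_xh_y)+O(1)$. Also $|\tS|\log(K_A/|\tS|)\le\sqrt{2kK_A}$, which is absorbed by $cK_A/2+Ck$. So Lemma~\ref{lem:count} gives
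\[
c\big(M_xM_y+H(S,T\cup T^+)+K_A+K_B\big)\le\frac k2\log(kh_xh_y)+Ck+C\sum_{j\in T^+}|\Delta_j(x)|.
\]
Take $T^+=\emptyset$ and use $kh_xh_y\le4M_xM_y/k$. This gives $M_xM_y\le Ck$ and $c\le kh_xh_y\le C$. Parts (a) and (b) follow.

It also follows that $h_x\ge c/M_y\ge cM_x/k>2k^{-3}$. By the minimality of $h_x$, and since $\log(1+t)\le\min(t,\sqrt t)$,
\[
k<\sum_i\log\Big(1+\frac{2\bar x_i}{h_x}\Big)\le\frac{Ck}{M_x}\sum_{i\notin S_s}x_i+C\sqrt{k|S_s|}.
\]
This proves (c).
\end{proof}

\subsection{Counting heavy parts}

By symmetry, we assume for the rest of this section that $M_x\le M_y$.

\begin{lemma}\label{lem:scales}
For every scale $s$, we have $s^2|S_s|\le C$ and $s^2|T_s|\le CM_y/M_x$.
\end{lemma}

\begin{proof}
Define
\begin{gather*}
\rho_s=sM_x,\qquad \mu_s=\frac{s|S_s|}{M_x}+\frac{s|T_s|}{M_y},\qquad \beta_s=\frac{M_{x^s}}{M_x}+\frac{M_{y^s}}{M_y},\qquad \eta_s=\frac{H(S_s,T_s)}k,\\
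\Gamma_s=1+\sum_{s'<s}\sqrt{\rho_{s'}\mu_{s'}\eta_{s'}},\qquad \chi_s=\sum_{s'<s}\sqrt{\mu_{s'}s'/s}.
\end{gather*}
We must show that $\rho_s\mu_s\le C$. Note that $\sum_s\mu_s\le4$, so this is clear wherever $\rho_s$ is bounded. Also $\beta_s\ge\mu_{s'}$ for all $s'\ge s$. Lemma~\ref{lem:whole}(b) gives $\eta_s\le C$. Hence $\chi_s\le C$, and $\Gamma_s\le C\sqrt{\rho_s}$ when $\rho_s\ge1$.

\emph{A recursion.} We claim that whenever $\rho_s\ge1$,
\begin{equation}\label{eq:rec}
\eta_s+\beta_s\le C\Big(\Gamma_s\sqrt{\mu_s/\rho_s}+\mu_s\chi_s^2+1/\rho_s\Big).
\end{equation}
Apply Lemma~\ref{lem:count} to $S_s,T_s,x^s,y^s$, with $g_x=h_x=g_y=h_y=s$ and all widths $2$. We use repeatedly that $M_x^2\le M_xM_y=\Theta(k)$.

The function $t\mapsto t-|t|/2$ is Lipschitz and equals $t/2$ for $t\ge0$. In~\eqref{eq:taylor} the terms with $\partial_1\Phi$ are nonnegative. By~\eqref{eq:Phi}, those with $y_j<1$, summed over $i\in S_s$, give at least $cM_{x^s}(M_y-M_{y^s})$. Add the corresponding term for columns and the term $cM_{x^s}M_{y^s}$. The total is at least $ck\beta_s$.

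It remains to bound the losses. By~\eqref{eq:cut} and~\eqref{eq:digits}, the residual terms in~\eqref{eq:taylor} lose at most
\[
C\sum_{s'<s}s'\sqrt{|S_s||T_{s'}|k\eta_{s'}}\le Ck\Gamma_s\sqrt{\mu_s/\rho_s}.
\]
By~\eqref{eq:digits}, $\|y-y^s\|_2\le\chi_s\sqrt{sM_y}$, so $|S_s|\,\|y-y^s\|_2^2\le Ck\mu_s\chi_s^2$. Both bounds also hold with the players exchanged.

Next, $|S_s|,|T_s|\le Ck\mu_s/\rho_s$ and $M_x/s\le M_y/s\le Ck$. Using $\log(1+t)\le\sqrt t$ and Cauchy--Schwarz, the other terms of $\Cost_A$ and $\Cost_B$, and the errors from~\eqref{eq:P1}, total at most $C\sqrt{k(|S_s|+|T_s|)}\le Ck\sqrt{\mu_s/\rho_s}$. Finally, Claim~\ref{cl:oneside} gives $\log n+\sqrt k\le CM_y\le Ck/\rho_s$. This proves~\eqref{eq:rec}.

\emph{Solving the recursion.} Let $a>0$ be a small constant, depending only on $X$. Consider the scales with $\rho_s\ge1/a$ in increasing order. One of the first $4/a^2+1$, say $s_0$, has $\mu_{s_0}\le a^2$. (If the scales run out here or below, then $\rho_s$ is bounded for all $s$ and we are done.) By~\eqref{eq:rec}, $\beta_{s_0}\le Ca$. Hence $\mu_s\le Ca$ for all $s\ge s_0$, and $\chi_s^2\le Ca$ for all $s\ge s_0/a$.

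For $a$ small and $s\ge s_0/a$, the term $C\mu_s\chi_s^2$ in~\eqref{eq:rec} is at most $\beta_s/2$. Therefore
\[
\rho_s\eta_s+\rho_s\mu_s\le C\big(\Gamma_s\sqrt{\rho_s\mu_s}+1\big).
\]
It follows that $\rho_s\mu_s\le C\Gamma_s^2$ and $\rho_s\eta_s\le C\Gamma_s^2$, and so
\[
\Gamma_{2s}\le\Gamma_s\big(1+C\sqrt{\mu_s}\big).
\]
So far no constant depends on $a$. Fix $a$ so that the last factor is at most $2^{1/4}$. Then $\Gamma_s\le C\rho_s^{1/4}$, and hence $\mu_s\le C\rho_s^{-1/2}$. The product of the factors $1+C\sqrt{\mu_s}$ is therefore bounded. So $\Gamma_s\le C$ and $\rho_s\mu_s\le C$.
\end{proof}

\begin{claim}\label{cl:lopsided}
Let $x_{i_0}$ be the largest coordinate of $x$. Then
\[
x_{i_0}\ge k^2,\qquad \|x\|_1\le Cx_{i_0},\qquad \sum_i\log^+x_i\le C\gamma\log n,\qquad \|y\|_1\le CM_y,\qquad M_x^2\le Ck/D.
\]
\end{claim}

\begin{proof}
Let $\nu=\sup_ss^2|S_s|$. Then $\|\bar x\|_2^2\le1+C\nu\log k$, and $\log k\le\gamma\log n\le L$. So Lemma~\ref{lem:entry}(b) gives
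\[
\sum_ie_0(x_i)\le C\|\bar x\|_2^2+CL|S_1|\le C(1+\nu)L.
\]
By Lemma~\ref{lem:scales} this is at most $\frac12\log n$ once $D$ is large. Since $x$ is normalized, $\kappa^2\|x\|_2^2\ge\log n$. Only $O(1)$ coordinates of $x$ exceed $1$, so $x_{i_0}\ge1/\kappa\ge k^2$. The second and third assertions follow, using~\eqref{eq:norm}.

Thus Claim~\ref{cl:oneside} must hold for $y$, which gives the fourth assertion and $\kappa\|y\|_2=o(1)$. The same estimate for $y$ now reads $\log n\le1+CLM_y/M_x$. So $M_y\ge cDM_x$, and the last assertion follows from $M_xM_y\le Ck$.
\end{proof}

\subsection{The lopsided case}

Let $m=\lceil M_x\rceil$. Let $A^\circ_j=N_{i_0j}-U_{i_0j}+\kappa G_{i_0j}$, which is independent of $Z$ and $B$ for a fixed row $i_0$. Let $\Lambda^\circ_j$ be its log-moment generating function, and put $\psi_j(t)=A^\circ_j-(\Lambda^\circ_j)'(\theta_{i_0}t)$. We first show that these entries must be unusually large on Bob's support.

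\begin{claim}\label{cl:lucky}
There is a constant $C_1$, depending only on $X$, such that $\omega=C_1/m$ satisfies $\sum_j\min(1,y_j/\omega)\,\psi_j(y_j)\ge ck$.
\end{claim}

\begin{proof}
By~\eqref{eq:P3} and Claim~\ref{cl:lopsided}, $u_B\ge-o(x_{i_0})$. For $j\in T$ we also have
$u_B-1\le(B\trans x)_j\le-x_{i_0}(Z_{i_0j}+1)+\|x\|_1\kappa\log n$.
Hence $Z_{i_0j}\le-3/4$ for all $j\in T$. Since $i_0\in S$ and $z'\ge0$ on $[0,\infty)$, the first inequality in~\eqref{eq:P3} gives
\[
\sum_jy_j\psi_j(y_j)\ge\tfrac34\|y\|_1-2\ge\tfrac12\|y\|_1.
\]
We have $|\psi_j(y_j)|\le C$. By Lemma~\ref{lem:entry}(c), there is a constant $C_2\ge1$ with $\psi_j(y_j)\le1/8$ whenever $y_j\ge C_2$. Summing Lemma~\ref{lem:scales} over scales gives $\sum_{j:\bar y_j\ge t}\bar y_j\le CM_y/(mt)$. Taking $t=\omega/C_2$, we get
\[
\sum_j(y_j-\omega)^+\psi_j(y_j)\le\tfrac18\|y\|_1+CC_2^2M_y/C_1\le\tfrac14\|y\|_1
\]
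for $C_1$ large. Subtract the two displays and divide by $\omega$.
\end{proof}

We next show that $y$ is nearly determined by a few heavy rows. Since $\sum_ss|S_s|\le2m$, one of the $2\delta^{-4}+1$ largest scales with $sm\le\delta^4$ has $s|S_s|\le\delta^4m$. Fix this $s$, and put
\[
\tS=S_s,\qquad\tx=x^s,\qquad\eps=\sqrt{sm},\qquad g=\frac{\eps}{\delta m}.
\]
Then $\eps\le\delta^2$, and $\eps$ is bounded below in terms of $\delta$ alone. We have $m/s=m^2/\eps^2\le Ck/(D\eps^2)$. So if $D$ is large enough in terms of $\delta$,
\begin{equation}\label{eq:params}
|\tS|\le m/s\le\delta^2k,\qquad gm\le\delta,\qquad|\tS|g^2\le\delta^2.
\end{equation}

For every column let $t_j=\Delta_j(\tx)$. Group the rows by block, or into a single group if $k<b^3$. For each group $\alpha$, let $\theta_\alpha$ be its tilt, and let $\xi_\alpha$ be $\sum_{i\in\alpha}(x_i-\tx_i)$ rounded to a multiple of $k^{-2}$. Define
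\[
d_j(r)=\phi_j\sum_\alpha\xi_\alpha z'(\theta_\alpha r).
\]
This approximates the bias that the light rows impose on a column of weight $r$. We have $d_j(0)=0$, and Lemma~\ref{lem:whole}(c) gives $d_j'(r)\ge cm/(1+r)^2$. Define a nondecreasing approximate inverse by
\[
F_j(t)=\begin{cases}0&\text{if }t\le\eps/\sqrt\delta,\\ \max\{r\in[0,\frac1{\eps m}]:d_j(r)\le t\}&\text{otherwise.}\end{cases}
\]
For an integer $\ell$, put $p(\ell,t)=1$ if $\ell=0$, and $p(\ell,t)=\delta\ell^{-2}e^{-2t^-}$ otherwise.

\begin{claim}\label{cl:determined}
There is $\ell\in\mathbb Z^n$ with $\prod_jp(\ell_j,t_j)\ge\exp(-C\delta^{1/13}k)$ such that the vector $\ty_j=(F_j(t_j)+g\ell_j)^+$ is supported in $T$ and satisfies $\|y-\ty\|_\infty\le g$.
\end{claim}

\begin{proof}
Among the columns outside $T$ with $t_j>0$, let $T^+$ consist of the $k$ with largest $t_j$, or all of them if there are fewer. Apply the column version of~\eqref{eq:taylor}. Since $\sum_i(x_i-\tx_i)\bar x_i\le\eps^2$, the last bound in~\eqref{eq:Phi} shows that the terms with $\partial_2\Phi$ sum to $d_j(y_j)+O(\eps)$. The quadratic error is $O(\eps^2)$. Also $\sum_{s'<s}s'\sqrt{|S_{s'}|}\le C\eps$. So~\eqref{eq:cut}, \eqref{eq:digits} and Lemma~\ref{lem:whole}(b) give
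\[
\sum_{j\in T\cup T^+}|t_j-\Delta_j(x)-d_j(y_j)|\le C\eps\sqrt{k(k+\Sigma)},\qquad\text{where }\Sigma=\sum_{j\in T^+}|\Delta_j(x)|.
\]
On $T^+$ we have $t_j>0$, $y_j=0$ and $\Delta_j(x)\le k^{-4}$. So the left side is at least $\Sigma-1$, which forces $\Sigma\le C\eps k$. Therefore
\[
\sum_{j\in T\cup T^+}|t_j-d_j(y_j)|\le C\eps k.
\]
In particular, every column outside $T\cup T^+$ has $t_j\le C\eps$, and so $F_j(t_j)=0$.

For $j\in T\cup T^+$ let $r_j=2+my_j+|t_j-d_j(y_j)|/\eps$. Then $\sum_jr_j\le Ck$, because $m\|y\|_1\le Ck$. We claim that
\begin{equation}\label{eq:inverse}
|y_j-F_j(t_j)|\le\frac{Cr_j^6\eps}{\sqrt\delta\,m}=C\sqrt\delta\,r_j^6\,g.
\end{equation}
If $\eps r_j^3\ge c$, the left side is at most $(r_j+1/\eps)/m\le Cr_j^6\eps/m$. Otherwise, consider the interval $[0,y_j+1/m]\subseteq[0,\frac1{\eps m}]$. On it $d_j'\ge cm/r_j^2$, and $d_j\ge t_j$ at its right endpoint. If $t_j>\eps/\sqrt\delta$, then $F_j(t_j)=d_j^{-1}(t_j)$ lies in this interval, within $C\eps r_j^3/m$ of $y_j$. If $t_j\le\eps/\sqrt\delta$, then $F_j(t_j)=0$ and $cmy_j/r_j^2\le d_j(y_j)\le\eps/\sqrt\delta+\eps r_j$. This proves~\eqref{eq:inverse}.

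For $j\in T$ let $\ell_j$ be the integer nearest to $(y_j-F_j(t_j))/g$. For $j\notin T$ let $\ell_j=-\lceil F_j(t_j)/g\rceil$. Then $\ty$ has the required support and accuracy. If $\ell_j\ne0$, then $j\in T\cup T^+$ and $r_j\ge c\delta^{-1/12}$. This follows from~\eqref{eq:inverse} on $T$, and from $t_j>\eps/\sqrt\delta$ on $T^+$. Moreover $|\ell_j|\le Cr_j^6$ and $t_j^-\le\eps r_j$. So each such column has
$\log(1/p(\ell_j,t_j))\le C\log r_j+2\eps r_j\le C\delta^{1/13}r_j$.
Summing over $j$ finishes the proof.
\end{proof}

The last count cannot afford to lose a constant factor per column, as Lemma~\ref{lem:count} does. We avoid that loss by a monotonicity argument.

\begin{proof}[Proof of Lemma~\ref{lem:support}]
A template now records $k$, the profile, $m$, $s$, $(\xi_\alpha)$, $\tS$, $\tx$ and $i_0\in\tS$. It contains neither $T$ nor $y$. Give it the weight
\[
\pi=e^{-C(\gamma\log n+\sqrt k)}\,|\tS|!\prod_{i\in\tS}\frac{q_i}{K_A(1+\tx_i/s)^2}.
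\]
There are at most $k^{1/3}$ groups, and $m,1/s\le k$, so the total weight is at most $1$.

A template determines $g$, $\omega$ and the functions $F_j$, and it determines each $t_j$ as a function of $B$. For $\ell\in\mathbb Z^n$, put $\ty_j=(F_j(t_j)+g\ell_j)^+$ and $\tau_j=c_1\min(1,\ty_j/\omega)$. Here $c_1\le1$ is a small constant depending only on $X$. Define
\[
\Xi=\sum_{\ell\in\mathbb Z^n}\ \prod_jp(\ell_j,t_j)\,e^{\tau_jA_j^\circ-\Lambda^\circ_j(\theta_{i_0}\ty_j+\tau_j)+\Lambda^\circ_j(\theta_{i_0}\ty_j)}
\prod_{i\in\tS}\sqrt{1+\cV(\theta_i\ty)}\;e^{J_i+\Delta_i(\ty)-|\Delta_i(\ty)|}.
\]
With probability $1-n^{-\gamma}$, every template has $\Xi\le n^\gamma\,\E\Xi/\pi$. We show that the template of a small equilibrium violates this. Write $W=\sum_{i\in\tS}(J_i+\frac12\log V_i)$.

\emph{The weight.} Use~\eqref{eq:params}, Claim~\ref{cl:lopsided}, $K_A\le Ck$, $k\ge c\log n$ and $\gamma\le\delta$. These give
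\begin{equation}\label{eq:final1}
\log(n^\gamma/\pi)\le W+|\tS|\log\frac{eK_A}{|\tS|}+\frac{2m}s+C(\gamma\log n+\sqrt k)\le W+C\delta k.
\end{equation}

\emph{The expectation.} Condition on $Z$ and $B$, which fixes $\ty$ for each $\ell$. The product $\prod_{i\in\tS}e^{J_i+\Delta_i(\ty)}$ is the density of a tilt of $N,U,G$, multiplied by $\prod_j\mathcal L_j(\ty_j)$, where
\[
\mathcal L_j(r)=\prod_{i\in\tS}e^{\theta_irZ_{ij}-z(\theta_ir)}.
\]
The factors involving $\tau_j$ tilt row $i_0$ further, by at most $1$. Under the resulting law the variables $\Delta_i(\ty)$ are independent, and $e^{-|\Delta_i(\ty)|}$ has mean at most $C/\sqrt{1+\cV(\theta_i\ty)}$. Since different columns are independent,
\[
\E\Xi\le C^{|\tS|}\prod_j\sum_{\ell\in\mathbb Z}\E\Big[p(\ell,t_j)\,\mathcal L_j\big((F_j(t_j)+g\ell)^+\big)\Big].
\]

We claim that for every bounded nondecreasing $f\ge0$ and every $a\in[-\infty,\infty)$,
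\begin{equation}\label{eq:monotone}
\E\big[\one_{t_j>a}\,\mathcal L_j(f(t_j))\big]\le\Pr[t_j>a].
\end{equation}
Let $\Pr_r$ be the law with density $\mathcal L_j(r)$. Increasing $r$ makes the independent variables $Z_{ij}$ stochastically larger, and so makes $t_j$ stochastically smaller. Since $t_j$ has a density, it suffices by approximation to treat a step function. Let $f=f_l$ on $(a_l,a_{l+1}]$, where $a=a_0<a_1<\dots<a_{l^*}=\infty$. The left side of~\eqref{eq:monotone} is
\[
\sum_l\big(\Pr\nolimits_{f_l}[t_j>a_l]-\Pr\nolimits_{f_l}[t_j>a_{l+1}]\big).
\]
Since $\Pr_{f_{l+1}}[t_j>a_{l+1}]\le\Pr_{f_l}[t_j>a_{l+1}]$, this sum is at most $\Pr_{f_0}[t_j>a]\le\Pr[t_j>a]$, as claimed.

By~\eqref{eq:monotone}, the term $\ell=0$ is at most $1$. For the other terms, note that $\|x-\tx\|_2\le1$, so~\eqref{eq:stable} gives $\cV(\phi_j\tx)\ge cV_j$. When the entries $B_{ij}$ are tilted by $\phi_j\tx_i$, the variable $t_j$ thus has density at most $C/\sqrt{V_j}$. Undoing this tilt gives $\Pr[t_j>-w]\le Ce^wq_j$. Now write $e^{-2t^-}=\int_0^\infty2e^{-2w}\one_{t>-w}\,dw$ and apply~\eqref{eq:monotone}. The terms with $\ell\ne0$ total at most $C\delta q_j$. Hence
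\begin{equation}\label{eq:final2}
\log\E\Xi\le C|\tS|+C\delta K_B\le C\delta k.
\end{equation}

\emph{The value.} Keep only the term $\ell$ given by Claim~\ref{cl:determined}. Then $|\tS|\,\|y-\ty\|_2^2\le|\tS|kg^2\le\delta^2k$. The vector $y-\ty$ is a convex combination of vectors with entries $\pm g$ on $T$. So~\eqref{eq:Phi}, \eqref{eq:taylor}, \eqref{eq:cut} and $H(S,T)\le Ck$ give
\[
\sum_{i\in\tS}|\Delta_i(\ty)|\le C\Big(1+gkm+gk\sqrt{|\tS|}+|\tS|kg^2\Big)\le C\delta k.
\]
By~\eqref{eq:stable}, $V_i\le C(1+\cV(\theta_i\ty))(1+\|y-\ty\|_2^2)$. Thus the product over $i\in\tS$ is at least $e^{W-C\delta k}$.

The function $t\mapsto\min(1,t/\omega)\psi_j(t)$ is $Cm$-Lipschitz between $y_j$ and $\ty_j$. By Claim~\ref{cl:lucky}, the exponents involving $\tau_j$ sum to at least
\[
\sum_{j\in T}\big(\tau_j\psi_j(\ty_j)-C\tau_j^2\big)\ge c_1(ck-Cgmk)-Cc_1^2k\ge c_2k-C\delta k,
\]
for a suitable $c_1$ and a constant $c_2>0$ depending only on $X$. Altogether,
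\[
\log\Xi\ge W+c_2k-C\delta^{1/13}k.
\]
Comparing with~\eqref{eq:final1} and~\eqref{eq:final2} gives $c_2\le C\delta^{1/13}$. This is false for small $\delta$.
\end{proof}

\section{Equilibria Have Large Mass}\label{sec:spread}

As in~\cite[Section 5]{BBHR20}, the reason is that a concentrated strategy cannot make many of the opponent's actions tie.

\begin{lemma}\label{lem:ties}
With probability $1-O(1/n)$, every equilibrium with $M_y\le n^\gamma$ satisfies $|S|\le n^{o(1)}bM_y^2$, and $\Pr[(Ay)_i>u]\le n^{-1+3\gamma}$ for all $i$.
\end{lemma}

\begin{proof}
Take the scale $s$ with $1/2<sM_y\le1$, and put $r=y-y^s$. Then $y^s$ has at most $d=\lceil2M_y^2\rceil$ nonzero coordinates, $\|r\|_1\le M_y$, and $\|r\|_2\le1$. Let $a_i=((\E A)r)_i$, which depends only on the block of $i$. Let $w=C\sqrt{\log n}$ with $C$ large. By Lemma~\ref{lem:bilinear}, applied to indicator vectors of $d$ rows, $|(Ar)_i-a_i|\le w$ for all but $2d$ \emph{exceptional} rows. In a fresh copy of the game, each row satisfies this inequality with probability at least $1-1/n$.

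For each $d$ there are $n^{O(d)}$ possible vectors $y^s$. Given such a vector, a block and a threshold, count the rows of the block for which $(Ay^s)_i$ exceeds the threshold. With probability $1-O(1/n)$, this count and its expectation are each at most twice the other plus $Cd\log n$, simultaneously for all choices. This follows from Chernoff bounds, since it suffices to consider $n$ quantiles as thresholds.

Every non-exceptional row has $(Ay^s)_i\le u-a_i+w$. Hence $\Pr[(Ay)_i>u+2w]\le Cbd\log n/n$ for every $i$. Lemma~\ref{lem:tail}, at the threshold $u+2w$, now gives
\[
\Pr[(Ay)_i\ge u-3w]\le Ce^{10w}\,bd\log n/n=n^{o(1)}bM_y^2/n.
\]
This proves the second assertion. Every non-exceptional row of $S$ has $(Ay^s)_i>u-a_i-2w$, an event whose probability is at most the last bound plus $1/n$. This proves the first.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
By Lemma~\ref{lem:support}, $|S|+|T|>n^{\gamma/2}=b^{500}$. By symmetry assume $|S|\ge b^{500}/2$. Lemma~\ref{lem:ties} gives $M_y\ge b^{200}$. Then $|T|\ge M_y\ge b^{200}$, and Bob's version of the same lemma gives $M_x\ge b^{50}$.
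\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:entry}}\label{app:entry}

Variance and relative entropy add over independent summands, so we treat the summands separately. The Gaussian contributes $\kappa^2t^2$ to $v$ and $\kappa^2t^2/2$ to $e$.

\paragraph{The noise and the zero-sum term.}
Both $N_{ij}$ and $Z_{ij}-1$ are regular with top $0$. Let $\xi$ be either one, and let $F(r)=\Pr[\xi\ge-r]$. For $t\ge1$ we have $\E e^{t\xi}\ge F(1/t)/e$. By regularity,
\[
\E\big[|t\xi|^3e^{t\xi}\big]\le F(1/t)+\sum_{l\ge0}8^{l+1}e^{-2^l}F(2^{l+1}/t)\le CF(1/t).
\]
For $t\le1$ we use that $\xi$ is bounded. In both cases $\E_t|t\xi|^3\le C\bar t^{\,3}$. So $\E_t|\xi|\le C\min(1,1/t)$, and the tilted variance of $t\xi$ is at most $C\bar t^{\,2}$. Integrating, the relative entropy is at most $C\log(1+t^2)$. For $Z_{ij}$ it is also at least $c\log(1+t^2)$, by the lower bound on $z''$.

\paragraph{Upper bounds for $U$.}
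Let $U$ have zero signal, and let $e_U(t)$ be its contribution to $e(t)$. Its normalizing constant lies in $[c,1]$. Put
\[
f(t)=-\log\E e^{-tU}=t\,\E_tU+e_U(t).
\]
Clearly $f(t)\le t$. For $t\ge4$, restricting the integral to $[t^{-1/2},2t^{-1/2}]$ gives $f(t)\le C\sqrt t$, and restricting it to $[0,1/t]$ gives $f(t)\le L+1+\log t$. Both $t\,\E_tU$ and $e_U(t)$ are nonnegative, so they obey the same bounds. Also $e_U(t)\le t^2$, since $U\in[0,1]$. The tilted probability that $tU>r$ is at most $e^{f(t)-r}$, so $\E_t(tU)^2\le C\bar t^{\,2}\log^2n$.

\paragraph{Lower bounds for $U$.}
A density bounded by $M$ has variance at least $1/(12M^2)$. The tilted density of $U$ is proportional to $e^{-\varphi(r)}$, where $\varphi(r)=1/(r+1/L)+tr$.
\begin{itemize}
\item For $t\le16$, the density is bounded by a constant.
\item For $16\le t\le L^2$, the minimum of $\varphi$ is at $t^{-1/2}-1/L$, and $\varphi''\le2t^{3/2}$ to its right. So $\varphi$ stays within $1$ of its minimum on an interval of length $t^{-3/4}$, and the density is at most $et^{3/4}$.
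\item For $t\ge L^2$, the minimum is at $0$ and $\varphi'\le t$, so the density is at most $et$.
\end{itemize}
Hence $v(t)\ge c\min(t^2,\sqrt t)$ for $t\le L^2$, and $v(t)\ge c$ for larger $t$.

At $t=L^2$, the variable $Y=1+LU$ has tilted density proportional to $e^{-L(Y+1/Y)}$ on $[1,1+L]$. So for fixed $a>0$, the event $Y\le1+a$ has tilted probability $1-o(1)$. Its untilted probability is at most $Ce^{-L/(1+a)}$. By data processing, $e_U(L^2)\ge(1-o(1))L$. The same holds for larger $t$, because $e_U$ is increasing.

\medskip
All assertions of the lemma follow by adding these estimates. Here we use that $te'(t)$ is the tilted variance of $tA_{ij}$, and that $\log t\le2\gamma\log n$.\qed

\section{Proof of Lemma~\ref{lem:tail}}\label{app:tail}

\paragraph{The entropy grows quickly.}
Suppose $\theta\le2$ and $|\cE(\theta y)-\log n|\le L/4$. Let $l$ be the number of coordinates of $\theta y$ that exceed $L^2$. By Lemma~\ref{lem:entry}(b), $l\le CD$ and
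\[
|\cE(\theta y)-lL|\le C\,\cV(\theta y)+CD\gamma\log n.
\]
Since $\log n=(D+\frac12)L$, the left side is at least $L/4$. For $\gamma\le c/D^2$ we conclude that $\cV(\theta y)\ge cL$.

Now $\theta\frac d{d\theta}\cE(\theta y)\ge\cV(\theta y)$. So for a suitable $\eps_0=c/D$ there are $\frac12\le\theta_-<1<\theta_+\le2$ with $\cE(\theta_\pm y)=(1\pm\eps_0)\log n$, and $\cV(\theta y)\ge cL$ on $[\theta_-,\theta_+]$. This proves the first assertion. By Lemma~\ref{lem:entry}(a) and~\eqref{eq:norm}, we also have $\cV(\theta y)\le C\log^3n$.

\paragraph{A local estimate.}
Fix $\theta\in[\theta_-,\theta_+]$, and let $V=\cV(\theta y)$ and $Y=\theta(Ay)_i-\sum_j\Lambda_{ij}(\theta y_j)$. Under the tilt with density $e^Y$, the mean of $Y$ is $E_\theta=\cE(\theta y)+o(1)$.

Split $Y$ into the part coming from $U,G$ and the independent part coming from $N,Z$. The first is log-concave with variance $(1+o(1))V$. So the tilted density of $Y$ is at most $C/\sqrt V$. The second has variance $O(V)$, and the third absolute central moments of its summands total $O(V)$. Hence, for any fixed $a>0$, it lies within $a\sqrt V$ of its mean with probability bounded below in terms of $a$ and $X$. This follows from Chebyshev's inequality if its variance is at most $a^2V/2$, and from the Berry--Esseen theorem otherwise, since $V\to\infty$. Convolving with the log-concave part, the tilted density of $Y$ is at least $c/\sqrt V$ on $[E_\theta,E_\theta+5]$. Undoing the tilt, for every real $r$,
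\begin{equation}\label{eq:local}
\Pr[Y\ge r]\le\frac{Ce^{-r}}{\sqrt V},\qquad\Pr[Y>E_\theta+4]\ge\frac{ce^{-E_\theta}}{\sqrt V}.
\end{equation}

\paragraph{Choosing the tilt.}
Let $u(\theta)=\sum_jy_j\Lambda'_{ij}(\theta y_j)$, so that $Y-E_\theta=\theta((Ay)_i-u(\theta))$. Consider the multiples of $n^{-3\gamma}$ in $[\theta_-,\theta_+]$. Both $u(\theta)$ and $E_\theta$ change by $o(1)$ from one to the next. At the first multiple, \eqref{eq:local} gives $\Pr[(Ay)_i>u(\theta)]\ge n^{-1+\eps_0-o(1)}$, so $u(\theta)\le u$.

Take the last multiple with $u(\theta)\le u$. Then $J=E_\theta+\theta(u-u(\theta))\ge E_\theta\ge0$, and $Y-J=\theta((Ay)_i-u)$. If $\theta$ is the last multiple in the interval, then $q\le1/n$. Otherwise $J\le E_\theta+1$, and~\eqref{eq:local} gives $\Pr[Y>J+3]\ge cq$. In both cases, \eqref{eq:local} gives $\Pr[Y\ge J-w]\le Ce^wq$.\qed

\end{document}
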